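\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\pD}{{}^{\mathfrak p}\!D}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}

\title[Connectedness in Ample Vector Bundles]
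{Connectedness in Ample Vector Bundles and Symmetric Degeneracy Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a connectedness theorem for the total space \(V\) of an ample vector
bundle of rank \(r\) on a projective scheme: if \(Z\) is irreducible of
dimension \(n>r\) and finite over \(V\), then the preimage of the zero section
is connected in dimension \(n-r-1\). The characteristic and the singularities
are arbitrary, and the bundle need not be globally generated.

This settles the conjecture of Fulton and Lazarsfeld on the connectedness of
symmetric degeneracy loci, which Tu proved for even ranks. We also obtain the
corresponding theorem for Lagrangian and orthogonal degeneracy loci. The method
is to place on the locus a constructible sheaf with the extension property of an
\(S_2\)-sheaf, and to prevent it from splitting by means of a Lefschetz theorem
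for perverse sheaves on \(V\).
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's connectedness theorem \cite[Exp.~XIII]{SGA2} says that \(r\)
equations in a complete local domain of dimension \(n>r\) define a set that is
connected in dimension \(n-r-1\). Hochster and Huneke \cite{HH} related
statements of this kind to the indecomposability of the canonical module. In
projective geometry, the equations are replaced by conditions on a section of an
ample vector bundle. Fulton and Lazarsfeld \cite{FL81} proved that if
\(u\colon F\to G\) is a map of vector bundles on an irreducible complex
projective variety \(X\), and \(F^\vee\otimes G\) is ample, then
\[
D_\rho(u):=\{x\in X:\rank u(x)\le\rho\}
\]
is connected whenever its expected dimension is positive.

They conjectured the same for symmetric and skew-symmetric maps; see
\cite{FL83} and the introduction of \cite{Tu}. In the symmetric case, \(F\) has
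rank \(e\), \(L\) is a line bundle, \(u\) is a section of
\(\Sym^2F^\vee\otimes L\), and the conjecture reads
\begin{equation}\label{conjecture}
\Sym^2F^\vee\otimes L\text{ ample and }\dim X>\binom{e-\rho+1}{2}
\quad\Longrightarrow\quad D_\rho(u)\text{ is connected}.
\end{equation}
Nonemptiness follows from \cite{FL83}. Tu \cite{Tu} proved the skew-symmetric
conjecture, and proved \eqref{conjecture} for even \(\rho\). For odd \(\rho\),
Harris and Tu \cite{HT} obtained connectedness under a dimension hypothesis that
exceeds the conjectured one by an amount growing with \(e-\rho\). Further cases
were obtained from vanishing theorems, under additional hypotheses
\cite{Laytimi,Manivel,Chaput}. Flenner and Ulrich \cite{FU} proved local
connectedness theorems for degeneracy loci of maps of modules. To our knowledge,
\eqref{conjecture} has remained open for odd ranks.

One step of our approach resembles a principle formulated by Xie \cite{Xie}. A coherent
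\(S_2\)-sheaf is recovered from its restriction to the complement of any closed
set of codimension at least \(2\), so it splits whenever such a complement is
disconnected. To prove that a locus is connected in codimension \(1\), it is
therefore enough to find an \(S_2\)-object supported on it and to show by other
means that this object does not split. Xie applies this to the non-\(S_2\) loci
of lattice rings, where the object is a deficiency module. We use an
analogous statement for constructible sheaves. Our object is the lowest cohomology
sheaf of a restricted intersection complex, and the reason it does not split is
the following Lefschetz theorem.

We work over an algebraically closed field \(\Bbbk\), and we allow bundles that
are \(q\)-ample in the sense of Sommese; the ample case is \(q=0\).

\begin{theorem}\label{intro_lefschetz}
Let \(E\) be a \(q\)-ample vector bundle of rank \(r\) on a projective scheme
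\(X\), with total space \(V\) and zero section \(i\colon X\to V\). For every
perverse sheaf \(K\) on \(V\), the restriction map
\[
H^p(V,K)\longrightarrow H^p(X,i^*K)
\]
is bijective for \(p<-r-q\) and injective for \(p=-r-q\).
\end{theorem}

Combined with the extension property, this gives an analogue of Grothendieck's
theorem.

\begin{theorem}\label{intro_connected}
In the setting of Theorem~\ref{intro_lefschetz}, let \(Z\) be an irreducible
variety of dimension \(n\), let \(f\colon Z\to V\) be finite, and set
\(Z_0:=f^{-1}(i(X))\). If \(n\ge r+q\), then \(Z_0\neq\varnothing\). If
\(n>r+q\), then \(Z_0\) is connected in dimension \(n-r-1\).
\end{theorem}

Since nothing is assumed about \(Z\) beyond irreducibility and dimension, the
parity of the rank plays no role in the application to \eqref{conjecture}.

\begin{theorem}\label{intro_symmetric}
Assume \(\chr\Bbbk\ne2\). Let \(X\) be an irreducible projective variety of
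dimension \(d\), let \(F\) be a vector bundle of rank \(e\), and let \(u\) be a
section of \(\Sym^2F^\vee\otimes L\). Suppose that this bundle is \(q\)-ample.
Let \(0\le\rho<e\) and \(c:=\binom{e-\rho+1}{2}\), and assume \(d>c+q\).
\begin{enumerate}
\item[(a)] \(D_\rho(u)\) is connected in dimension \(d-c-1\). In particular,
\eqref{conjecture} holds for all ranks.
\item[(b)] If \(X\) is normal, then the map of \'etale fundamental groups
\(\pi_1(D_\rho(u))\to\pi_1(X)\) is surjective.
\item[(c)] If \(\dim D_\rho(u)=d-c\), then the dualizing sheaf of
\(D_\rho(u)\) is indecomposable. If in addition \(D_\rho(u)\) is regular in
codimension \(1\), then it is irreducible.
\end{enumerate}
\end{theorem}

The method also reaches loci that are given by symmetric or skew-symmetric
matrices only locally. Such loci occur in the Brill--Noether theory of Prym
varieties; see \cite{DP}, and \cite{Debarre} for earlier connectedness and
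Lefschetz results.

\begin{theorem}\label{intro_isotropic}
Assume \(\chr\Bbbk\ne2\). Let \(X\) be an irreducible projective variety of
dimension \(d\), and let \(\mathcal W\) be a vector bundle of rank \(2e\) with a
nondegenerate \(L\)-valued form, either skew-symmetric \((\epsilon=1)\) or
symmetric \((\epsilon=-1)\). Let \(F_1,F_2\subseteq\mathcal W\) be isotropic
subbundles of rank \(e\) such that \(F_1^\vee\otimes F_2^\vee\otimes L\) is
\(q\)-ample. For \(1\le k\le e\), set
\[
\Sigma_k:=\{x\in X:\dim(F_1(x)\cap F_2(x))\ge k\},\qquad
c(k):=k(k+\epsilon)/2.
\]
If \(\epsilon=-1\), assume that \(k\) has the (constant) parity of
\(\dim(F_1(x)\cap F_2(x))\). Then \(\Sigma_k\ne\varnothing\) if
\(d\ge c(k)+q\), and \(\Sigma_k\) is connected in dimension \(d-c(k)-1\) if
\(d>c(k)+q\).
\end{theorem}

We close with further rank conditions, a statement on higher cohomology, and an
example showing that the bound in Theorem~\ref{intro_symmetric} is sharp.

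\subsection{Notation}
Schemes are separated and of finite type over \(\Bbbk\), and varieties are
reduced. Connected spaces are nonempty, and \(\dim\varnothing=-1\). For
\(t\ge0\), a scheme \(W\) is \emph{connected in dimension \(t\)} if
\(W\setminus T\) is connected for every closed \(T\) with \(\dim T<t\). For
\(W\) equidimensional of dimension \(t+1\), this is connectedness in codimension
\(1\).

We fix a prime \(\ell\ne\chr\Bbbk\), set \(\Lambda:=\overline{\mathbb Q}_\ell\),
and omit Tate twists. A \emph{complex} is an object of the bounded constructible
derived category of \(\Lambda\)-sheaves. We write \(D^{\ge m}\) and \(\cH^p\)
for the standard \(t\)-structure and its cohomology, and \(\pD^{\ge m}\) and
\(\pH^p\) for the perverse one. The functors \(f_*,f_!,f^*,f^!\) are derived.

\section{Ample bundles and perverse sheaves}

This section collects the standard facts on which the proofs rest.

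\subsection{Ample bundles}
Let \(E\) be a vector bundle of rank \(r\ge1\) on a projective scheme \(X\). The
total spaces of \(E\) and \(E^\vee\) are
\[
\pi\colon V=\Spec\Sym E^\vee\to X,\qquad \pi'\colon V'=\Spec\Sym E\to X,
\]
with zero sections \(i\) and \(i'\). Following \cite{Sommese}, \(E\) is
\emph{\(q\)-ample} if, for some \(b>0\), the line bundle \(\mathcal O(b)\) on
\(\bP(E)=\Proj\Sym E\) is globally generated and defines a morphism
\(\bP(E)\to\bP^N\) with fibers of dimension at most \(q\). This property is
preserved by finite pullback.

\begin{lemma}\label{contraction}
If \(E\) is \(q\)-ample, there is a proper morphism \(g\colon V'\to\bA^{N+1}\)
such that \(g^{-1}(0)=i'(X)\) as sets and all other fibers have dimension at
most \(q\).
\end{lemma}

\begin{proof}
The sections of \(\mathcal O(b)\) defining \(\bP(E)\to\bP^N\) are functions on
\(V'\), homogeneous of degree \(b\) on the fibers, whose common zero set is
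\(i'(X)\). Let \(g\) be the map they define. By the graded Nakayama lemma,
\((\pi',g)\colon V'\to X\times\bA^{N+1}\) is finite, so \(g\) is proper. For
\(y\ne0\), the fiber \(g^{-1}(y)\) maps with finite fibers to the fiber of
\(\bP(E)\to\bP^N\) over \([y]\).
\end{proof}

\subsection{Perverse estimates}
The following estimates are in \cite[\S\S2.2, 4.1, 4.2]{BBD}. Part (d) is
Artin's vanishing theorem, and (e) follows from it by imposing one equation at a
time.

\begin{proposition}\label{estimates}
Let \(K\in\pD^{\ge m}(W)\).
\begin{enumerate}
\item[(a)] If \(\iota\colon T\to W\) is a closed immersion, then
\(\iota^!K\in\pD^{\ge m}(T)\subseteq D^{\ge m-\dim T}(T)\).
\item[(b)] If the fibers of \(f\colon W\to W'\) have dimension at most \(q\),
then \(f_*K\in\pD^{\ge m-q}\). In particular, \(f_*K\in\pD^{\ge m}\) if \(f\) is
finite or an open immersion.
\item[(c)] If \(f\colon W'\to W\) is smooth of relative dimension \(r\), then
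\(f^*K\in\pD^{\ge m+r}\).
\item[(d)] If \(f\colon W\to W'\) is affine, then \(f_!K\in\pD^{\ge m}\).
\item[(e)] If a closed subset \(T\subseteq W\) is locally defined by \(r\)
equations, then \(K|_T\in\pD^{\ge m-r}\).
\end{enumerate}
\end{proposition}

\subsection{Intersection complexes}
For an irreducible variety \(Z\) of dimension \(n\), let \(\IC_Z\) be its
intersection complex, a perverse sheaf, and set \(I_Z:=\IC_Z[-n]\). If
\(f\colon Z'\to Z\) is smooth and \(Z'\) is irreducible, then
\(f^*I_Z\cong I_{Z'}\).

\begin{lemma}\label{IC}
We have \(I_Z\in D^{\ge0}\cap\pD^{\ge n}\). The space
\(H^0(Z,I_Z)=H^0(Z,\cH^0I_Z)\) is one-dimensional, and is spanned by a section
\(1_Z\) whose germ at every point is nonzero.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{estimates}(a) with \(T=Z\). Let
\(j\colon U\to Z\) be the smooth locus and \(\iota\colon T\to Z\) its
complement. By the definition of the intermediate extension,
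\(\iota^!I_Z\in\pD^{\ge n+1}(T)\subseteq D^{\ge2}(T)\). Hence
\(\cH^0I_Z\cong R^0j_*\Lambda_U\). As \(U\) is connected and dense, the
constant section \(1\) has the stated properties.
\end{proof}

\section{Lefschetz and connectedness theorems}

\subsection{The extension property}
We first give the constructible counterpart of the extension and decomposition
statements for \(S_2\)-sheaves in \cite[Lem.~3.1, Thm.~3.2, Thm.~3.4]{Xie}. The
depth condition used there is replaced by a perverse bound.

\begin{proposition}\label{criterion}
Let \(m\ge1\), let \(K\in D^{\ge0}(W)\cap\pD^{\ge m}(W)\), and set
\(\cF:=\cH^0K\).
\begin{enumerate}
\item[(a)] Let \(T\subseteq W\) be closed with \(\dim T\le m-2\), and let
\(j_\nu\colon U_\nu\to W\) be the connected components of \(W\setminus T\). Then
\[
\cF\cong\bigoplus_\nu R^0(j_\nu)_*(\cF|_{U_\nu}).
\]
\item[(b)] If \(H^0(W,K)\) is one-dimensional and is spanned by a section of
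\(\cF\) with no zero germ, then \(W\) is connected in dimension \(m-1\).
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let \(\iota\) and \(j\) be the inclusions of \(T\) and \(W\setminus T\). By
Proposition~\ref{estimates}(a), \(\iota^!K\in D^{\ge2}\). The triangle
\(\iota_*\iota^!K\to K\to j_*j^*K\) therefore gives
\(\cF\cong\cH^0(j_*j^*K)=R^0j_*j^*\cF\).

(b) Let \(T\) be as in (a). Taking global sections gives
\(H^0(W,K)\cong\bigoplus_\nu H^0(U_\nu,\cF)\). The given section restricts
nontrivially to each \(U_\nu\), so every summand is nonzero. Hence there is
exactly one.
\end{proof}

\subsection{A Lefschetz theorem for the zero section}
For the rest of this section, \(E\) is a \(q\)-ample bundle of rank \(r\) on a
projective scheme \(X\). Let \(w\colon V'\setminus i'(X)\to V'\) be the
inclusion. For a complex \(G\) on \(V'\), set
\[
Q(G):=R\Gamma_c(V',w_*w^*G).
\]
This is a triangulated functor. Since \(X\) is proper, there is a triangle
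\begin{equation}\label{Q_triangle}
R\Gamma(X,i'^!G)\longrightarrow R\Gamma_c(V',G)\longrightarrow Q(G).
\end{equation}
The positivity of \(E\) enters only through part (a) of the next lemma.

\begin{lemma}\label{Q_lemma}
\begin{enumerate}
\item[(a)] If \(G\in\pD^{\ge m}(V')\), then \(Q(G)\in D^{\ge m-q}\).
\item[(b)] If \(M\) is a complex on \(X\), then \(Q(\pi'^*M)=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take \(g\) as in Lemma~\ref{contraction}. Let
\(g^\circ\colon V'\setminus i'(X)\to\bA^{N+1}\setminus\{0\}\) be its
restriction, and let \(h\colon\bA^{N+1}\setminus\{0\}\to\bA^{N+1}\) be the
inclusion. Since \(g\) is proper,
\[
g_!w_*w^*G=g_*w_*w^*G=h_*g^\circ_*w^*G.
\]
This complex lies in \(\pD^{\ge m-q}(\bA^{N+1})\) by
Proposition~\ref{estimates}(b). Now apply Proposition~\ref{estimates}(d) to
\(\bA^{N+1}\to\Spec\Bbbk\).

(b) As \(\pi'^!=\pi'^*[2r]\), we may take \(G=\pi'^!M\). The composite of
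counits
\[
M=i'^!\pi'^!M\longrightarrow\pi'_!\pi'^!M\longrightarrow M
\]
is the identity. The second arrow is an isomorphism because \(\pi'\) is a vector
bundle, so the first is also an isomorphism. Applying \(R\Gamma(X,-)\) to it
gives the first arrow of \eqref{Q_triangle}.
\end{proof}

To pass from \(V\) to \(V'\), we use a form of the Radon transform of perverse
sheaves \cite{Brylinski}, in which only the hyperplanes avoiding the origin are
kept. The case \(m=0\) below contains Theorem~\ref{intro_lefschetz}.

\begin{theorem}[Lefschetz theorem for the zero section]\label{lefschetz}
Let \(K\in\pD^{\ge m}(V)\). Then the restriction map
\(H^p(V,K)\to H^p(X,i^*K)\) is bijective for \(p<m-r-q\) and injective for
\(p=m-r-q\).
\end{theorem}

\begin{proof}
Let \(\bar\pi\colon\overline V\to X\) be the bundle of lines in
\(V\times\bA^1\), with points written \([v:t]\). Let \(j\colon V\to\overline V\)
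be the open set \(t\neq0\), and let \(i_\infty\colon V_\infty\to\overline V\) be
its complement. Set
\[
\overline K:=j_*K,\qquad U:=\overline V\setminus i(X)=\{[v:t]:v\ne0\}.
\]
Then \(\overline K\in\pD^{\ge m}\) and \(i_\infty^!\overline K=0\). Since
\(\overline V\) is proper, we have a triangle
\[
R\Gamma_c(U,\overline K)\longrightarrow R\Gamma(V,K)\longrightarrow
R\Gamma(X,i^*K).
\]
Thus it suffices to prove that
\begin{equation}\label{goal}
R\Gamma_c(U,\overline K)\in D^{\ge m-r-q+1}.
\end{equation}

Let \(B:=\overline V\times_XV'\), with projections
\(\alpha\colon B\to\overline V\) and \(\beta\colon B\to V'\), and define
\[
H:=\{([v:t],\varphi)\in B:\varphi(v)=t\}.
\]
We use three properties of \(H\), each of which is read off from its equation.
\begin{enumerate}
\item[(i)] \(H\) is a bundle of hyperplanes in the projective bundle \(\beta\).
Hence \(\beta_H\colon H\to V'\) is proper and
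\(\beta^\circ\colon B\setminus H\to V'\) is affine.
\item[(ii)] \(\alpha\) induces a locally trivial \(\bA^{r-1}\)-bundle
\(\alpha_H\colon H\to U\).
\item[(iii)] \(\beta_H^{-1}(i'(X))=\{\varphi=0,\ t=0\}\), and \(\alpha_H\) maps
this set isomorphically onto \(V_\infty\subseteq U\).
\end{enumerate}
Set
\[
G:=\beta^\circ_!\bigl((\alpha^*\overline K)|_{B\setminus H}\bigr),\qquad
R:=(\beta_H)_*\alpha_H^*(\overline K|_U).
\]
By proper base change, \(\beta_*\alpha^*\overline K=\pi'^*\bar\pi_*\overline K\).
The decomposition of \(B\) into \(B\setminus H\) and \(H\) therefore gives a
triangle
\[
G\longrightarrow\pi'^*\bar\pi_*\overline K\longrightarrow R.
\]
The map \(\alpha\) is smooth of relative dimension \(r\). So (i) and
Proposition~\ref{estimates}(c),(d) give \(G\in\pD^{\ge m+r}\). By
Lemma~\ref{Q_lemma},
\begin{equation}\label{QR_bound}
Q(R)\cong Q(G)[1]\in D^{\ge m+r-q-1}.
\end{equation}

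It remains to compute \(Q(R)\). Let \(\kappa\colon V_\infty\to H\) be the closed
immersion given by (iii). By (ii), \(\alpha_H^*=\alpha_H^![2-2r]\). Base change
for \(i'^!\) and \((\beta_H)_*\) now yields
\[
i'^!R\cong(\bar\pi|_{V_\infty})_*\,\kappa^!\alpha_H^!(\overline K|_U)[2-2r]
\cong(\bar\pi|_{V_\infty})_*\,i_\infty^!\overline K[2-2r]=0.
\]
Hence, by \eqref{Q_triangle}, (i) and (ii),
\[
Q(R)\cong R\Gamma_c(V',R)\cong R\Gamma_c\bigl(H,\alpha_H^*(\overline K|_U)\bigr)
\cong R\Gamma_c(U,\overline K)[2-2r].
\]
Comparing with \eqref{QR_bound}, we find that \(H^p_c(U,\overline K)=0\) when
\(p+2r-2<m+r-q-1\). This is \eqref{goal}.
\end{proof}

\begin{remark}
If \(X\) is smooth and \(K\) is the constant sheaf on the graph of a section,
then Theorem~\ref{lefschetz} is, with \(\Lambda\)-coefficients, the
Sommese--Lazarsfeld theorem on zero loci \cite{Sommese},
\cite[\S7.1]{Lazarsfeld}. The idea of exploiting ampleness through an affine
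variety attached to the dual bundle comes from that theorem and from
\cite{FL81}. In \cite{FL81} and \cite{Tu}, the degeneracy locus is first
written as the image of a zero locus on a Grassmann bundle, and in the symmetric
case this step is sensitive to the parity of the rank. Allowing an arbitrary
\(K\) makes the step unnecessary.
\end{remark}

\subsection{The connectedness theorem}
For a morphism \(f\colon Z\to V\), write \(Z_0:=f^{-1}(i(X))\). Parts (a) and
(b) below give Theorem~\ref{intro_connected}.

\begin{theorem}[Connectedness theorem]\label{connectedness}
Let \(Z\) be an irreducible variety of dimension \(n\), and let
\(f\colon Z\to V\) be finite.
\begin{enumerate}
\item[(a)] If \(n\ge r+q\), then \(Z_0\) is nonempty, and each of its
irreducible components has dimension at least \(n-r\).
\item[(b)] If \(n>r+q\), then \(Z_0\) is connected in dimension \(n-r-1\).
\end{enumerate}
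\end{theorem}

\begin{proof}
We have \(f_*I_Z\in\pD^{\ge n}(V)\). By Theorem~\ref{lefschetz} with \(p=0\) and
proper base change, the restriction map
\begin{equation}\label{restriction}
\Lambda\cdot1_Z=H^0(Z,I_Z)\longrightarrow H^0(Z_0,I_Z|_{Z_0})
\end{equation}
is injective if \(n\ge r+q\) and bijective if \(n>r+q\).

(a) The injectivity of \eqref{restriction} shows that \(Z_0\neq\varnothing\).
The dimension bound follows from Krull's height theorem, since \(Z_0\) is
locally defined in \(Z\) by \(r\) equations.

(b) By Lemma~\ref{IC} and Proposition~\ref{estimates}(e), \(I_Z|_{Z_0}\) lies in
\(D^{\ge0}\cap\pD^{\ge n-r}\). By \eqref{restriction}, its \(H^0\) is
one-dimensional and is spanned by the restriction of \(1_Z\), which has no zero
germ. Apply Proposition~\ref{criterion}(b).
\end{proof}

As in the local theorems of Grothendieck and of Hochster and Huneke,
irreducibility can be weakened to a connectedness hypothesis.

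\begin{corollary}
Let \(f\colon Z\to V\) be finite and let \(t\ge r+q\). Suppose that \(Z\) is
connected in dimension \(t\) and that its irreducible components have dimension
greater than \(t\). Then \(Z_0\) is connected in dimension \(t-r\).
\end{corollary}

\begin{proof}
Call two irreducible components of \(Z\) adjacent if their intersection has
dimension at least \(t\). The resulting graph is connected. Indeed, otherwise
\(Z\) would be covered by two proper unions of components meeting in dimension
less than \(t\), and removing their intersection would disconnect \(Z\).

Let \(T\subseteq Z_0\) be closed with \(\dim T<t-r\). For each component \(Z'\)
of \(Z\), the set \(Z'_0\setminus T\) is connected by
Theorem~\ref{connectedness}(b). If \(Z'\) and \(Z''\) are adjacent, then
Theorem~\ref{connectedness}(a), applied to a largest component of
\(Z'\cap Z''\), gives \(\dim(Z'_0\cap Z''_0)\ge t-r\). Hence
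\(Z'_0\setminus T\) meets \(Z''_0\setminus T\), and \(Z_0\setminus T\) is
connected.
\end{proof}

\section{Degeneracy loci}

In this section \(X\) is an irreducible projective variety of dimension \(d\).
We first treat loci cut out by a subvariety of a vector bundle, and then the
isotropic loci of Theorem~\ref{intro_isotropic}.

\subsection{Symmetric degeneracy loci}
Let \(C_0\subseteq\bA^r\) be an irreducible closed subvariety. We say that a
closed subvariety \(C\subseteq V\) is \emph{of type \(C_0\)} if \(X\) is covered
by open sets \(U\) on which some trivialization of \(E\) carries \(C\) to
\(U\times C_0\). Such a \(C\) is irreducible.

\begin{theorem}\label{loci}
Let \(E\) be \(q\)-ample of rank \(r\), and let \(C\subseteq V\) be of type
\(C_0\), where \(C_0\) has codimension \(c\) in \(\bA^r\). Let \(s\) be a section
of \(E\) and set \(D:=s^{-1}(C)\). Assume \(d>c+q\).
\begin{enumerate}
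\item[(a)] \(D\) is connected in dimension \(d-c-1\).
\item[(b)] If \(X\) is normal, then \(\pi_1(D)\to\pi_1(X)\) is surjective.
\item[(c)] If \(\dim D=d-c\), then \(\omega_D\) is indecomposable. If in
addition \(D\) is regular in codimension \(1\), then \(D\) is irreducible.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The map \(f\colon C\to V\), \(v\mapsto v-s(\pi(v))\), is a closed immersion,
and \(\pi\) identifies \(f^{-1}(i(X))\) with \(D\). Since
\(\dim C=d+r-c>r+q\), Theorem~\ref{connectedness} applies.

(b) Let \(X'\to X\) be a connected finite \'etale cover. Then \(X'\) is normal,
hence irreducible, and the pullbacks of \(E\), \(C\) and \(s\) satisfy the
hypotheses. By (a), \(D\times_XX'\) is connected. This is the usual criterion
for surjectivity.

(c) By Theorem~\ref{connectedness}(a), \(D\) is equidimensional, so (a) says
that it is connected in codimension \(1\). The sheaf \(\omega_D\) is \(S_2\) with
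support \(D\). At a point \(x\) of codimension at most \(1\), the endomorphism
ring of \(\omega_{D,x}\) is a quotient of \(\mathcal O_{D,x}\), so this stalk is
indecomposable. Hence \(\omega_D\) is indecomposable by \cite[Thm.~1.1]{Xie}.
Finally, if \(D\) is regular in codimension \(1\), then its regular locus is
dense, and is connected by (a). So \(D\) is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro_symmetric}]
Take \(E=\Sym^2F^\vee\otimes L\), and let \(C\) be the locus of forms of rank at
most \(\rho\). Trivializing \(F\) and \(L\) shows that \(C\) is of type \(C_0\),
the variety of symmetric \(e\times e\) matrices of rank at most \(\rho\). This
variety is the image of the space of \(\rho\times e\) matrices under
\(A\mapsto A^{\mathsf T}A\), so it is irreducible, and its codimension is
\(\binom{e-\rho+1}{2}\). Apply Theorem~\ref{loci} with \(s=u\).
\end{proof}

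\subsection{Lagrangian and orthogonal degeneracy loci}
In Theorem~\ref{intro_isotropic}, the form induces a map
\[
b\colon F_1\longrightarrow\mathcal W/F_2\cong F_2^\vee\otimes L
\]
whose kernel at \(x\) is \(F_1(x)\cap F_2(x)\). Applying Theorem~\ref{loci}
directly to \(b\) would require \(d>k^2+q\). To reach the bound \(c(k)+q\), we
parametrize subspaces of the kernel of dimension about \(k/2\), and recover the
required sheaf on \(\Sigma_k\) as a direct summand.

We use the decomposition theorem \cite[\S\S5.3--5.4, 6.1--6.2]{BBD}: if \(\mu\)
is a projective morphism from an irreducible variety \(Z\), then
\(\mu_*\IC_Z\) is the direct sum of its shifted perverse cohomology sheaves, and
these are semisimple.

\begin{proof}[Proof of Theorem~\ref{intro_isotropic}]
Let \(Y\to X\) be the bundle of maximal isotropic subspaces \(F\) of
\(\mathcal W\). If \(\epsilon=-1\), we keep only the family on which
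\(\dim(F\cap F_1)\equiv k\pmod 2\), and the integers \(m\) below are taken
congruent to \(k\). The map \(Y\to X\) is smooth with irreducible fibers, and
\(F_2\) defines a section \(s\colon X\to Y\). The Schubert stratum
\[
Y_m:=\{F:\dim(F\cap F_1)=m\}
\]
is irreducible of codimension \(c(m)\). The closure of \(Y_k\) is
\(\Omega:=\bigcup_{m\ge k}Y_m\), and \(\Sigma_k=s^{-1}(\Omega)\).

Let \(a\) be the integer for which \(k\in\{2a,\,2a-\epsilon\}\). Let
\(\bG\to X\) be the Grassmann bundle of \(a\)-dimensional subspaces of \(F_1\),
and set
\[
\widetilde Y:=\{(A,F)\in\bG\times_XY:A\subseteq F\},\qquad
\widetilde X:=\{A\in\bG:A\subseteq F_2\}=\widetilde Y\times_{Y,s}X.
\]
Over \(\bG\), the variety \(\widetilde Y\) is the bundle of maximal isotropic
subspaces of \(A^\perp/A\), in one family if \(\epsilon=-1\). Hence it is
irreducible and smooth over \(X\), and a dimension count gives
\(\dim\widetilde Y=\dim Y-c(a)\). Let \(\mu\colon\widetilde Y\to Y\) be the
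projection. On any scheme over \(X\), write \(I\) for the pullback of \(I_X\).
Thus \(I=I_{\widetilde Y}\) on \(\widetilde Y\). Finally, set
\[
p:=c(k)-a^2 .
\]

\emph{Step 1: \(I_\Omega[-p]\) is a direct summand of \(\mu_*I\).}
Put \(M:=\mu_*\IC_{\widetilde Y}\). We first work over the smooth locus of
\(X\), where \(\widetilde Y\) is smooth. The fibers of \(\mu\) over \(Y_m\) are
empty for \(m<a\), and are Grassmannians of dimension \(a(m-a)\) for \(m\ge a\).
So the top nonzero cohomology sheaf of \(M|_{Y_m}\) is constant of rank one and
lies in degree \(\delta(m)-\dim Y_m\), where
\[
\delta(m):=2a(m-a)-c(m)+c(a)=\tfrac12(m-a)(3a-\epsilon-m).
\]
On the integers, this function attains its maximum at \(m=2a\) and
\(m=2a-\epsilon\). The maximum is
\[
\delta:=\delta(k)=\tfrac12a(a-\epsilon)=a^2-c(a).
\]
Hence \(\pH^\nu M=0\) for \(\nu>\delta\). At the generic point of \(\Omega\), a
perverse sheaf has no cohomology in degrees greater than \(-\dim\Omega\).
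Therefore, on a dense open subset of \(\Omega\),
\[
\cH^{-\dim\Omega}(\pH^\delta M)\cong\cH^{\delta-\dim\Omega}(M)\cong\Lambda .
\]
A simple perverse sheaf contributes to the left side at the generic point of
\(\Omega\) only if its support is \(\Omega\). Returning to all of \(X\), the
semisimplicity of \(\pH^\delta M\) shows that \(\IC_\Omega\) is one of its
summands. Since \(M\) is self-dual, \(\IC_\Omega\) is also a summand of
\(\pH^{-\delta}M\). Thus \(\mu_*I=M[-\dim\widetilde Y]\) has the summand
\[
\IC_\Omega[\delta-\dim\widetilde Y]=I_\Omega[\delta+c(a)-c(k)]=I_\Omega[-p].
\]

Fix such a splitting. By proper base change, the restriction map
\begin{equation}\label{small_map}
H^0(\Omega,I_\Omega)\longrightarrow H^0(\Sigma_k,s^*I_\Omega)
\end{equation}
is then a direct summand of the restriction map
\begin{equation}\label{big_map}
H^p(\widetilde Y,I)\longrightarrow H^p(\widetilde X,I).
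\end{equation}

\emph{Step 2: the restriction map}
\begin{equation}\label{grass_map}
H^p(\bG,I)\longrightarrow H^p(\widetilde X,I)
\end{equation}
\emph{is injective if \(d\ge c(k)+q\) and bijective if \(d>c(k)+q\).}
This is the situation considered in \cite{FL81}, with coefficients in \(I\). Let
\(V\) be the total space of \(F_1^\vee\otimes F_2^\vee\otimes L\), which has rank
\(e^2\). Define
\[
N:=\{(A,\psi)\in\bG\times_XV:\psi|_A=0\},\qquad
f\colon N\to V,\quad (A,\psi)\mapsto\psi-b .
\]
Then \(N\) is a vector bundle over \(\bG\), the map \(f\) is proper, and
\(f^{-1}(i(X))\cong\widetilde X\).

Locally on \(X\) and up to translation, \(f\) is the product of the identity of
\(X\) with a proper map \(f_0\) from a smooth variety of dimension \(e^2-a^2\) to
the space of \(e\times e\) matrices. The matrices of corank \(m\ge a\) form a
variety of dimension \(e^2-m^2\), over which the fibers of \(f_0\) have
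dimension \(a(m-a)\). Since \(2a(m-a)\le m^2-a^2\), the map \(f_0\) is semismall
onto its image, so \((f_0)_*\Lambda[e^2-a^2]\) is perverse. Exterior products of
perverse sheaves are perverse, and hence
\[
f_*I\in\pD^{\ge d+e^2-a^2}(V).
\]
We have \(H^p(V,f_*I)=H^p(N,I)=H^p(\bG,I)\). Theorem~\ref{lefschetz} now shows
that \eqref{grass_map} is injective if \(p\le d-a^2-q\), and bijective if the
inequality is strict. As \(p=c(k)-a^2\), this is the claim.

\emph{Step 3: nonemptiness.} Assume \(d\ge c(k)+q\). Let
\(\xi\in H^p(\widetilde Y,I)\) be the class corresponding to \(1_\Omega\). The
\(\Lambda\)-cohomology of the fibers of \(\widetilde Y\to\bG\) is generated by
the Chern classes of the tautological bundle \(F\). By the Leray--Hirsch
theorem, \(\xi\) is a sum of products of polynomials in these classes with
classes from \(H^*(\bG,I)\). In particular, \(\xi\) extends to a class
\(\eta\in H^p(\bG\times_XY,I)\).

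Choose a smooth point \(x\in X\) and a point \(y\in\Omega\) above it. The germ of
\(1_\Omega\) at \(y\) is nonzero, so \(\xi\) is nonzero on \(\mu^{-1}(y)\).
Hence \(\eta\) is nonzero on \(\bG_x\times\{y\}\). Since \(Y_x\) is connected,
the K\"unneth formula shows that \(\eta\) is also nonzero on
\(\bG_x\times\{s(x)\}\). Thus \(s^*\eta\ne0\) in \(H^p(\bG,I)\). By Step 2, its
restriction to \(\widetilde X\) is nonzero. That restriction is the image of
\(\xi\) under \eqref{big_map}. Therefore \eqref{small_map} is nonzero, and
\(\Sigma_k\ne\varnothing\).

\emph{Step 4: connectedness.} Assume \(d>c(k)+q\). The surjection
\eqref{grass_map} factors through \eqref{big_map}, by pullback along
\(\widetilde Y\to\bG\). Hence \eqref{big_map} and its summand \eqref{small_map}
are surjective. Together with Step 3, this shows that
\(H^0(\Sigma_k,s^*I_\Omega)\) is one-dimensional and is spanned by the
restriction of \(1_\Omega\).

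The section \(s(X)\) is locally defined in \(Y\) by \(\dim Y-d\) equations. So
Proposition~\ref{estimates}(e) gives
\(s^*I_\Omega\in D^{\ge0}\cap\pD^{\ge d-c(k)}\), and
Proposition~\ref{criterion}(b) finishes the proof.
\end{proof}

\subsection{Examples and applications}

\subsubsection{Other rank conditions}
Taking \(C_0\) to be a determinantal or Pfaffian variety in
Theorem~\ref{loci} recovers the theorem of \cite{FL81} and the skew-symmetric
theorem of \cite{Tu}. One may also fix complete flags of subbundles of \(F\) and
of quotients of \(G\). The rank conditions on \(u\colon F\to G\) attached to a
permutation then correspond to a matrix Schubert variety, which is irreducible
of codimension equal to the length of the permutation \cite{Fulton}. If
\(F^\vee\otimes G\) is ample, the resulting locus is therefore connected
whenever \(d\) exceeds that length.

No equations or desingularization of \(C_0\) are needed. For example, the theorem
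applies to the locus where a section of an ample bundle
\(F_1\otimes F_2\otimes F_3\) has border rank at most \(\rho\), with \(c\) the
codimension of the corresponding secant variety.

\subsubsection{Higher cohomology}
When more is known about the singularities of \(C_0\), Theorem~\ref{lefschetz}
controls the higher cohomology of the locus as well.

\begin{proposition}
Let \(X\) be smooth, let \(E\) be \(q\)-ample of rank \(r\), and let
\(C\subseteq V\) be of type \(C_0\), where \(C_0\) is a cone with
\(\Lambda_{C_0}\in\pD^{\ge r-\gamma}\). For every section \(s\), the map
\[
H^p(X,\Lambda)\longrightarrow H^p(s^{-1}(C),\Lambda)
\]
is bijective for \(p<d-\gamma-q\) and injective for \(p=d-\gamma-q\).
\end{proposition}

\begin{proof}
By Proposition~\ref{estimates}(c), \(\Lambda_C\in\pD^{\ge d+r-\gamma}\). A cone
has the cohomology of a point, so \(H^*(X,\Lambda)\cong H^*(C,\Lambda)\). Apply
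Theorem~\ref{lefschetz} to the constant sheaf on the translate of \(C\) by
\(-s\).
\end{proof}

For instance, if \(\chr\Bbbk\ne2\), the symmetric matrices of rank at most one
form the cone \(\bA^e/\{\pm1\}\). Its constant sheaf is a summand of the direct
image of \(\Lambda_{\bA^e}\), so we may take \(\gamma=\binom e2\). Thus, if \(X\)
is smooth and \(\Sym^2F^\vee\otimes L\) is ample, \(D_1(u)\) has the
\(\Lambda\)-cohomology of \(X\) in all degrees below its expected dimension.

\subsubsection{Sharpness of the bound}
Let \(\Bbbk=\mathbb C\) and \(c=\binom{e-\rho+1}{2}\), with \(0\le\rho<e\). A
general symmetric \(e\times e\) matrix of quadratic forms on \(\bP^c\) has rank
at most \(\rho\) on a reduced finite set of \(2^c\deg C_0\ge2\) points. Pull this
matrix back to \(X=\bP^c\times\bP^q\). We obtain a section \(u\) of a direct sum
of copies of \(\mathcal O(2,0)\), which is \(q\)-ample. Here \(d=c+q\), and
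\(D_\rho(u)\) is a disjoint union of at least two copies of \(\bP^q\). Hence the
hypothesis \(d>c+q\) in Theorem~\ref{intro_symmetric} cannot be weakened for any
\(e\), \(\rho\) and \(q\).

\end{document}
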